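\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bU}{\mathbf U}
\newcommand{\ba}{\mathbf a}
\newcommand{\ua}{u_{\rm app}}
\newcommand{\wt}{\mathsf e}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
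\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Steady streaming around a vibrating body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A body that vibrates rapidly in a viscous fluid drives a mean current. The formal theory of Rayleigh, Schlichting, Stuart and Riley predicts that this current solves equations of Navier--Stokes type, in which the no-slip condition is replaced by an explicit slip velocity. We prove this prediction for Leray solutions around an arbitrary smooth body, in two and three dimensions, as long as the limit flow is smooth. The streaming Reynolds number is kept fixed, so the limit equations are nonlinear. The only restriction on the amplitude is the linear stability of the flat Stokes layer. We verify it below an explicit amplitude, and we show that our estimate fails when the layer is unstable.
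\end{abstract}

\section{Main results}

An oscillating flow along a wall produces a current whose time average is not zero. This effect, called steady streaming, transports sediment under sea waves and is used to mix fluids and trap particles in small devices. Its simplest instance is a rigid body vibrating in an incompressible fluid.

\medskip
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a connected open set with bounded complement and smooth boundary $\Gamma$. We take the size of the body as unit of length and the viscous time as unit of time. In the frame of the body, the velocity solves the {\bf Navier--Stokes equations}
\begin{equation}\label{NS}
\begin{gathered}
\cN(u)+\nabla p=0,\qquad \cN(u):=\p_tu+u\cdot\nabla u-\Delta u,\qquad \dv u=0,\\
u_{|\Gamma}=0,\qquad u\to u_\infty:=\eps^{-1}\re\big(A(t)e^{it/\eps^2}\big)\quad\text{as }|x|\to\infty.
\end{gathered}
\end{equation}
The amplitude $A(t)\in\C^d$ is smooth and independent of $\eps$. If $U_0$ is the dimensional velocity, $\omega$ the frequency and $\nu$ the viscosity, then $|A|^2=U_0^2/(\omega\nu)$ is the {\bf streaming Reynolds number}. We study the limit $\eps\to0$ on a fixed time interval $[0,T]$, which contains about $\eps^{-2}$ periods.

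\subsection{Physical predictions for steady streaming}

$\bullet$ {\bf The linear response} goes back to Stokes. Put $\tau=t/\eps^2$. Away from the wall, $\eps u$ is close to the potential flow
\[
U=\re\big(\bU(t,x)e^{i\tau}\big),\qquad \dv\bU=0,\qquad \bU\cdot n_{|\Gamma}=0,
\]
where $\bU-A$ is a square integrable gradient and $n$ is the unit normal pointing into the fluid. At distance $\eps Y$ from a point $\sigma\in\Gamma$, the Stokes layer
\begin{equation}\label{stokes}
b_{-1}=-\re\big(\bU(t,\sigma)e^{-\lambda Y}e^{i\tau}\big),\qquad \lambda=\frac{1+i}{\sqrt2},
\end{equation}
must be added to restore the no-slip condition.

\medskip
$\bullet$ {\bf The nonlinear effects in the layer} were computed by Rayleigh \cite{Ra} for sound waves and by Schlichting \cite{Sc} for a vibrating cylinder. They found a mean tangential velocity that does not vanish at the edge of the layer. Their formula was extended to travelling waves and to general surfaces in \cite{LH,Ny,HJ}. In our notation it reads
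\begin{equation}\label{slip}
v_R=-\tfrac14\re\Big[\nabla^\Gamma_{\bU^*}\bU+(2+3i)(\dv_\Gamma\bU^*)\,\bU\Big]\quad\text{on }\Gamma,
\end{equation}
where $*$ denotes complex conjugation and $\nabla^\Gamma$ is the covariant derivative on $\Gamma$. For $d=2$ and real $A$, this is Rayleigh's law $v_R=-\frac34\bU\p_\sigma\bU$.

Stuart \cite{St} and Riley \cite{Ri1,Ri2} observed that the outer current is governed by the streaming Reynolds number, and that its inertia cannot be neglected when this number is of order one. The predicted {\bf streaming system} is
\begin{equation}\label{limit}
\p_tv+v\cdot\nabla v+(\curl v)\times v_S-\Delta v+\nabla q=0,\qquad \dv v=0,\qquad v_{|\Gamma}=v_R,
\end{equation}
with $v\to0$ at infinity. Here $v_S=-\frac12\im(\bU^*\cdot\nabla\bU)$ is the Stokes drift, which vanishes for rectilinear vibrations. The corresponding term is the vortex force of Craik and Leibovich \cite{CL}; for $d=2$ it means $(\curl v)v_S^\perp$. A systematic formal derivation of such systems is given by Ilin and Morgulis \cite{IM}.

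\medskip
$\bullet$ {\bf Experiments} support this picture for laminar layers; see the review \cite{Ri2}. It cannot be expected to hold at all amplitudes, because the Stokes layer eventually becomes unstable. Its energy stability was studied by von Kerczek and Davis \cite{KD}. Blennerhassett and Bassom \cite{BB} located its first unstable Floquet mode numerically, at $U_0/\sqrt{2\omega\nu}\approx708$.

\subsection{Mathematical description of steady streaming}

Averaging for viscous fluids under fast forcing was justified by Simonenko \cite{Si}. Levenshtam \cite{Le} obtained expansions that include boundary layers, and Chepyzhov, Pata and Vishik \cite{CPV} treated singularly oscillating forces. In these works the oscillating velocity stays bounded as the frequency grows. The streaming Reynolds number then tends to zero and the slip is absent from the leading order. To our knowledge, \eqref{limit} has not been derived rigorously for any fixed $A\ne0$.

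\medskip
Our {\bf construction of an approximate solution} uses the scheme of Bianchini, Dalibard and Saint-Raymond \cite{BDS} for the reflection of internal waves. One starts from a linear oscillating layer, sorts its self-interactions by time frequency, and lifts each trace with a linear boundary operator. At frequency zero the layer lifts one condition too few, and the remaining trace is passed to an outer mean flow. The boundary conditions are enforced exactly, so that an energy inequality is available. In \cite{BDS} the mean flow is a negligible corrector. Here the missing condition is \eqref{slip}, and the mean flow is the main unknown.

\medskip
The {\bf stability of the approximation} needs further arguments. Its Lipschitz norm is of order $\eps^{-2}$, so Gronwall's lemma alone gives the useless factor $\exp(CT/\eps^2)$.
\begin{itemize}
\item[(i)] The outer strain has size $\eps^{-1}$ but mean zero in time. We remove it by a normal form, in the spirit of Schochet \cite{Sch}. We regularize the normal form at scale $\eps$, so that it is compatible with the no-slip condition and with weak solutions.
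\item[(ii)] The shear in the layer has size $\eps^{-2}$, and viscosity dominates it only for small amplitudes. For Ekman layers on flat walls, Rousset \cite{Ro} and Masmoudi and Rousset \cite{MR} replaced smallness by spectral stability. We borrow from them the separate treatment of low, intermediate and high tangential frequencies. We handle the intermediate ones by a local duality argument, which applies to curved walls and to Leray solutions.
\end{itemize}

\subsection{Notation}

\begin{itemize}
\item $\|\cdot\|$ is the norm of $L^2(\Omega)$, and $H^\infty=\bigcap_mH^m(\Omega)$. The closures of the smooth compactly supported divergence-free fields in $L^2$ and $H^1$ are $H$ and $V$. The orthogonal projection $\bP$ onto $H$ is bounded on each $H^m$. We write $f\equiv g$ when $f-g$ is a gradient.
\item In a collar $\{y<y_0\}$ of $\Gamma$ we write $x=\sigma+yn(\sigma)$ and $Y=y/\eps$. The cut-off $\chi(y)$ equals $1$ near $0$ and is supported in $[0,y_0)$. We put $\wt=e^{-cy/\eps}\mathbf 1_{y<y_0}$, where $c>0$ may change from line to line. Hardy's inequality gives $\|w/y\|_{L^2(y<y_0)}\le C\|\nabla w\|$ for $w\in V$.
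\item An \emph{outer field} is a trigonometric polynomial in $\tau$ with coefficients in $C^\infty([0,T];H^\infty)$.
\item A \emph{profile} is a trigonometric polynomial in $\tau$ whose coefficients are smooth in $(t,\sigma,Y)$ and decay exponentially in $Y$ with all their derivatives. Vector profiles are tangent to $\Gamma$.
\item $\langle\cdot\rangle$ is the mean in $\tau$, and $\p_\tau^{-1}$ is the primitive with mean zero. Outer fields and profiles are evaluated at $\tau=t/\eps^2$, $Y=y/\eps$.
\end{itemize}

\subsection{The stability result}

For $\rho\ge0$ and $k>0$, let $W_\rho=\rho\re((1-e^{-\lambda Y})e^{i\tau})$ and $\Delta_k=\p_Y^2-k^2$. The Orr--Sommerfeld equation of the flat Stokes layer is
\begin{equation}\label{OS}
(\p_\tau+ikW_\rho)\Delta_k\varphi-ik(\p_Y^2W_\rho)\varphi=\Delta_k^2\varphi\quad(Y>0),\qquad \varphi=\p_Y\varphi=0\quad(Y=0).
\end{equation}
It is well posed in $H^1_0(\R_+)$. Let $\cM(\rho,k)$ be its propagator over one period, and set
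\[
R_c=\sup\big\{R:\ \cM(\rho,k)\text{ has spectral radius }<1\text{ for all }\rho\le R,\ k>0\big\}.
\]
This number is universal, and Lemma \ref{lem:OS} shows that $R_c\ge\sqrt2$. Leray solutions of \eqref{NS} exist globally; their definition is recalled in the Appendix.

\begin{thm}\label{thm:main}
Let $A\in C^\infty([0,T];\C^d)$ and let $v\in C^\infty([0,T];H^\infty)$ solve \eqref{limit}. Let
\[
\ua=\eps^{-1}(U+\chi b_{-1})+v+u_{\rm osc}+O_{L^2}(\eps^{1/2})
\]
be the field constructed in Proposition \ref{prop:app}, where $u_{\rm osc}$ is a potential flow with mean zero in $\tau$. Assume that
\begin{equation}\label{hyp}
R:=\max_{[0,T]\times\R\times\Gamma}|U(t,\tau,\sigma)|<R_c .
\end{equation}
Then there are $c_0,C,\eps_0>0$ such that, for $\eps<\eps_0$, every Leray solution $u$ of \eqref{NS} with $\|(u-\ua)(0)\|\le c_0\eps^{(d-2)/2}$ satisfies
\begin{equation}\label{stab}
\sup_{[0,T]}\|u-\ua\|+\Big(\int_0^T\|\nabla(u-\ua)\|^2dt\Big)^{1/2}\le C\big(\|(u-\ua)(0)\|+\eps\big).
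\end{equation}
\end{thm}

No preparation of the data is needed if the vibration is switched on smoothly. Define the mean flow by
\[
\bar u(t)=\frac1{2\pi\eps^2}\int_{t-2\pi\eps^2}^t(u-u_\infty)(s)\,ds,\qquad 2\pi\eps^2\le t\le T.
\]

\begin{cor}\label{cor:rest}
Suppose that $A$ vanishes near $t=0$ and satisfies \eqref{hyp}. Let $v$ be the smooth solution of \eqref{limit} with $v(0)=0$. If $d=3$, assume that it exists on $[0,T]$; if $d=2$, this is automatic. Then, for small $\eps$, every Leray solution starting from rest satisfies
\[
\sup_t\|\bar u(t)-v(t)\|\le C\eps^{1/2},\qquad \sup_t\big\|\bar u(t)-v(t)-\chi\langle b_0\rangle(t)\big\|\le C\eps ,
\]
where $\langle b_0\rangle$ is the explicit profile \eqref{b0}. The first rate is sharp unless $v_R$ vanishes identically.
\end{cor}

The stability of the layer cannot be dispensed with.

\begin{thm}\label{thm:sharp}
Let $A$, $v$, $\ua$ be as in Theorem \ref{thm:main}, without assumption \eqref{hyp}. Suppose that $\cM(|e\cdot\bU(0,\sigma_0)|,k)$ has spectral radius $>1$ for some $\sigma_0\in\Gamma$, some unit tangent vector $e$ at $\sigma_0$ and some $k>0$. Then the conclusion of Theorem \ref{thm:main} is false for every choice of $c_0,C,\eps_0$.
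\end{thm}

\begin{rmk}
Some comments are in order.
\begin{itemize}
\item For real $A$, formula \eqref{slip} gives the classical values $-\frac32|A|^2\sin2\theta$ on the unit circle and $-\frac{45}{32}|A|^2\sin2\theta$ on the unit sphere, where $\theta$ is measured from the axis of vibration. In these two cases $R=2\max|A|$ and $R=\frac32\max|A|$.
\item Theorem \ref{thm:main} is unconditional for $R<\sqrt2$. The computations of \cite{BB} indicate that $R_c\approx10^3$, which corresponds to streaming Reynolds numbers above $10^5$. We neither prove nor use this value.
\item The constants depend on $T$. We make no claim about $t\to\infty$, or about the mean flow above the threshold. Instability results related to Theorem \ref{thm:sharp}, for other boundary layers, are in \cite{DG}.
\end{itemize}
\end{rmk}

Section \ref{sec:lin} contains the linear analysis of the layer. The approximate solution is built in Section \ref{sec:nl}, and the three statements above are proved in Section \ref{sec:acc}.

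\section{Linear viscous boundary layers}\label{sec:lin}

We first determine which traces a layer can lift. We then turn the stability of the flat layer into a local bound on the normal velocity.

\subsection{Boundary operators}

Let $K=\nabla_\Gamma n$ and $\mu=\det(I+yK)$. If $\alpha(\sigma,y)$ is tangent to $\Gamma$ and $\beta(\sigma,y)$ is a scalar, then
\[
\dv\big((I+yK)\alpha+\beta n\big)=\mu^{-1}\big(\dv_\Gamma(\mu\alpha)+\p_y(\mu\beta)\big).
\]
Hence, for every tangent field $a(\sigma,y)$, the field
\[
\cP a=\mu^{-1}\big[(I+yK)\p_ya-(\dv_\Gamma a)n\big]
\]
is divergence free. For a profile $b$ and a tangent field $a(\sigma)$, put
\begin{gather*}
\fn[b]=\dv_\Gamma\int_0^\infty b\,dY,\qquad \cB b=\cP\Big(-\eps\chi\int_{y/\eps}^\infty b\,dY\Big),\\
\cQ b=(I-\bP)\cP\Big(\chi\int_0^\infty b\,dY\Big),\qquad \cT a=\cP(\chi\,y\,a).
\end{gather*}
The three fields $\cB b$, $\cQ b$, $\cT a$ are divergence free. Moreover $\cB b=\chi b+O(\eps\wt)$, the field $\cQ b$ is an outer field and a gradient, and
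\begin{equation}\label{traces}
\cB b_{|\Gamma}=b_{|Y=0}+\eps\,\fn[b]\,n,\qquad \cQ b\cdot n_{|\Gamma}=-\fn[b],\qquad \cT a_{|\Gamma}=a.
\end{equation}

\begin{lem}\label{lem:profile}
Let $F$ be a profile and $h(t,\tau,\sigma)$ a smooth tangent field, trigonometric polynomial in $\tau$. There is a unique profile $b$ with $(\p_\tau-\p_Y^2)b+F=0$ such that $b_{|Y=0}-h$ is independent of $\tau$. Its mean is
\[
\langle b\rangle(Y)=\int_Y^\infty(Y'-Y)\langle F\rangle(Y')\,dY' .
\]
\end{lem}

\begin{proof}
For a frequency $m\ne0$, the equation $(im-\p_Y^2)b_m=-F_m$ has exactly one decaying homogeneous solution, up to a factor. The trace can therefore be prescribed, and the solution decays exponentially. For $m=0$ there is no decaying homogeneous solution, and we integrate twice from infinity.
\end{proof}

Thus the mean tangential trace is the one condition that the layer cannot lift.

\subsection{Stability of the flat layer}

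We equip $H_0^1(\R_+)$ with the norm $\|\varphi\|_k^2=\|\varphi'\|_{L^2}^2+k^2\|\varphi\|_{L^2}^2$, where $'=\p_Y$.

\begin{lem}\label{lem:OS}
The Cauchy problem for \eqref{OS} has a unique solution in $C_\tau H_0^1\cap L^2_{\tau,\rm loc}H_0^2$. Its propagator $E_{\rho,k}(\tau,\tau')$ is continuous in $(\rho,k)$ for the operator norm. One has $R_c\ge\sqrt2$. If $R<R_c$ and $0<\kappa<1$, there are $C,c>0$ such that
\begin{equation}\label{decay}
\|E_{\rho,k}(\tau,\tau')\|\le Ce^{-c(\tau-\tau')}\qquad(\tau\ge\tau',\ \rho\le R,\ \kappa\le k\le1/\kappa).
\end{equation}
\end{lem}

\begin{proof}
The weak form of \eqref{OS}, for $g\in H_0^2$, is
\[
\frac d{d\tau}(\varphi,g)_k+\int\Delta_k\varphi\,\Delta_kg^*+ik\int\big[W_\rho(\varphi'g^{*\prime}+k^2\varphi g^*)-W_\rho'\varphi g^{*\prime}\big]=0 .
\]
This is a parabolic problem with pivot space $H_0^1$ and form domain $H_0^2$, so Lions' theorem applies. After the change of variable $Y\mapsto kY$, the scalar product no longer depends on $k$, and the coefficients depend continuously on $(\rho,k)$ in $L^\infty$. The energy estimate for the difference of two solutions then gives norm continuity.

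Taking $g=\varphi$ yields
\[
\frac12\frac d{d\tau}\|\varphi\|_k^2+D\le k\rho\int e^{-Y/\sqrt2}|\varphi||\varphi'|,\qquad D=\|\varphi''\|_{L^2}^2+2k^2\|\varphi'\|_{L^2}^2+k^4\|\varphi\|_{L^2}^2 .
\]
By the boundary conditions, $k|\varphi||\varphi'|\le Yk\|\varphi'\|_{L^2}\|\varphi''\|_{L^2}\le YD/(2\sqrt2)$. The right-hand side is therefore at most $\rho D/\sqrt2$. Since $D\ge k^2\|\varphi\|_k^2$, solutions decay exponentially when $\rho<\sqrt2$.

Finally, each $(\rho,k)$ with $\rho\le R<R_c$ has an integer $m$ with $\|\cM(\rho,k)^m\|<1/2$. This inequality persists nearby, and \eqref{decay} follows by compactness and periodicity.
\end{proof}

We now work in the half-space $\R^d_+$, with coordinates $(X,Y)$, and write vectors as $z=(z_h,z_d)$. Let $\ba\in\C^{d-1}$ and
\begin{equation}\label{Wflat}
W=\re\big(\ba(1-e^{-\lambda Y})e^{i\tau}\big).
\end{equation}
With $\mathcal D=-\p_\tau-W\cdot\nabla_X-\Delta$, the adjoint of the Navier--Stokes operator linearized at $(W,0)$ is
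\[
\cA\phi=\mathcal D\phi+(W'\cdot\phi_h)e_d .
\]
For a scalar $f$, the field $\Phi[f]=(\nabla_X\p_Yf,-\Delta_Xf)$ is divergence free. It vanishes at $Y=0$ if $f$ and $\p_Yf$ do. Since $[\p_Y,\mathcal D]=-W'\cdot\nabla_X$, we have
\begin{equation}\label{AH}
\begin{gathered}
\cA\Phi[f]=\nabla(\mathcal D\p_Yf)+(\cH f)e_d,\\
\cH f:=\p_\tau\Delta f+\Delta^2f+W\cdot\nabla_X\Delta f+2W'\cdot\nabla_X\p_Yf .
\end{gathered}
\end{equation}
Take the Fourier transform in $X$, with variable $k\ne0$. Up to a shift in $\tau$, the function $k\cdot W$ equals $|k|W_\rho$ with $\rho=|k\cdot\ba|/|k|$. Up to the same shift, the transformed operator $-\cH_k$ is the formal adjoint of the operator in \eqref{OS} with parameters $(\rho,|k|)$.

Until the end of this section we fix $R<R_c$ and assume $\max_\tau|\re(\ba e^{i\tau})|\le R$, so that $\rho\le R$. All constants are uniform in $\ba$. Put
\[
\|f\|_\cX=\sum_{|\alpha|\le4}\Big(\|\p_X^\alpha f\|_{L^2_{\tau,X}H^3_Y}+\|\p_X^\alpha\p_\tau f\|_{L^2_{\tau,X}H^1_Y}\Big).
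\]

\begin{lem}\label{lem:adj}
Let $G\in L^2(\R\times\R^d_+)$ vanish for $\tau>\tau_1$ and for $Y>M$. Suppose that its Fourier transform in $X$ is supported in $\{\kappa\le|k|\le1/\kappa\}$. Then $\cH f=G$ has a solution that vanishes for $\tau\ge\tau_1$, satisfies $f=\p_Yf=0$ at $Y=0$, and obeys
\[
\|(1+Y)f\|_\cX\le C_{M,\kappa}\|G\|_{L^2}.
\]
\end{lem}

\begin{proof}
By Plancherel's theorem it suffices to argue for fixed $k$, with uniform constants. The backward propagator of $\cH_k$ is the adjoint of the propagator of \eqref{OS} for the scalar product $(\cdot,\cdot)_{|k|}$. Duhamel's formula and \eqref{decay} give $\|f\|_{L^2H^1}\le C\|G\|_{L^2}$. It follows that
\[
\p_\tau\Delta_{|k|}f+\Delta_{|k|}^2f=G_1,\qquad \|G_1\|_{L^2H^{-1}}\le C\|G\|_{L^2}.
\]
Testing with $\p_\tau f$ bounds $\p_\tau f$ in $L^2H^1$. The equation then bounds $\p_Y^4f$ in $L^2H^{-1}$, hence $f$ in $L^2H^3$.

So far we have not used the support of $G$ in $Y$. Let $m=1+Y/(1+\delta Y)$ with $0<\delta<1$; its derivatives are bounded uniformly in $\delta$. Then $mf$ satisfies the same boundary conditions and $\cH_k(mf)=mG+[\cH_k,m]f$. The commutator involves only $\p_\tau f$, $\p_\tau\p_Yf$ and $\p_Y^jf$ for $j\le3$, so it is bounded in $L^2$ by $C\|G\|_{L^2}$. We apply the first part to $mf$ and let $\delta\to0$.
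\end{proof}

\subsection{A local bound on the normal velocity}

Given $\tau_0\le\tau_1$ and $L\ge M\ge1$, let
\begin{gather*}
I=(\tau_0-2L,\tau_0+2L)\cap(-\infty,\tau_1),\qquad Q=I\times\{|X|<2L,\ 0<Y<2L\},\\
Q'=Q\cap\{|\tau-\tau_0|<L,\ |X|<L,\ Y<M\}.
\end{gather*}
A field $\phi$ on $\R\times\R^d_+$ is \emph{admissible} if it is divergence free, vanishes at $Y=0$ and outside $Q$, and has finite norm
\[
\|\phi\|_\cZ=\|\phi\|_{L^2H^2}+\|\p_\tau\phi\|_{L^2L^2}.
\]

\begin{lem}\label{lem:local}
For all $\eta>0$ and $M\ge1$ there are $L\ge M$ and $C>0$ with the following property. Let $z$ be divergence free and zero at $Y=0$, with $z,\nabla z\in L^2(Q)$. Suppose that $|\int_Qz\cdot\cA\phi|\le\Lambda\|\phi\|_\cZ$ for all admissible $\phi$. Then
\[
\|z_d\|_{L^2(Q')}\le\eta\|\nabla z\|_{L^2(Q)}+C\Lambda .
\]
\end{lem}

\begin{proof}
Let $\theta\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and put
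\[
\zeta=\theta\Big(\frac{\tau-\tau_0}L\Big)\theta\Big(\frac{|X|}L\Big)\theta\Big(\frac YL\Big),\qquad g=\zeta z_d\mathbf 1_{Y<M}\mathbf 1_{\tau<\tau_1},\qquad N=\|\nabla z\|_{L^2(Q)}.
\]
Hardy's inequality gives $\|z/Y\|_{L^2(Q)}\le2N$. Split $g=g_{\rm lo}+G+g_{\rm hi}$ according to the frequency ranges $|k|<\kappa$, $\kappa\le|k|\le1/\kappa$ and $|k|>1/\kappa$.

For high frequencies, $\|g_{\rm hi}\|_{L^2}\le\kappa\|\nabla_Xg\|_{L^2}\le C_M\kappa N$. For low frequencies we use incompressibility. When $Y<M$,
\[
\zeta z_d=-\int_0^Y\big(\dv_X(\zeta z_h)-\nabla_X\zeta\cdot z_h\big)\,dY',
\]
and hence $\|g_{\rm lo}\|_{L^2}\le C_M(\kappa+L^{-1})N$.

For the remaining part $G$, let $f$ be given by Lemma \ref{lem:adj}. The field $\Phi[\zeta f]$ is admissible, with norm at most $C_{M,\kappa}\|G\|_{L^2}$. Every term of $[\cH,\zeta]f$ contains a derivative of $\zeta$, multiplied by a derivative of $f$ that is controlled by $\|\cdot\|_\cX$. Therefore
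\[
\|(1+Y)[\cH,\zeta]f\|_{L^2}\le C_{M,\kappa}L^{-1}\|G\|_{L^2}.
\]
The gradient in \eqref{AH} is orthogonal to $z$, so
\[
\|G\|_{L^2}^2=\int_Qz_d\,\zeta\cH f=\int_Qz\cdot\cA\Phi[\zeta f]-\int_Qz_d[\cH,\zeta]f\le C_{M,\kappa}(\Lambda+L^{-1}N)\|G\|_{L^2}.
\]
Altogether $\|g\|_{L^2}\le(C_M\kappa+C_{M,\kappa}L^{-1})N+C_{M,\kappa}\Lambda$. We choose $\kappa$ small and then $L$ large.
\end{proof}

\section{Weakly nonlinear system}\label{sec:nl}

We now correct the linear solution. Assumption \eqref{hyp} is not used in this section.

\begin{prop}\label{prop:app}
Let $v\in C^\infty([0,T];H^\infty)$ solve \eqref{limit}. There are outer fields $u_0,u_1,u_2$ and profiles $b_0,b_1,b_2$ such that $\ua=u^I+u^B$, where
\[
u^I=\eps^{-1}U+u_0+\eps u_1+\eps^2u_2,\qquad u^B=\cB(\eps^{-1}b_{-1}+b_0+\eps b_1+\eps^2b_2),
\]
has the following properties.
\begin{itemize}
\item[(i)] It is divergence free and vanishes on $\Gamma$. Moreover $u_0=v+u_{\rm osc}$, with $u_{\rm osc}=\cQ b_{-1}$.
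\item[(ii)] One has $\cN(\ua)\equiv r:=r^I+r^B$, where $\|r^I\|_{L^2\cap L^\infty}\le C\eps$ and $|r^B|\le C\wt$.
\item[(iii)] One has $|\ua|\le C\eps^{-1}$ and
\[
\nabla\ua=\eps^{-1}\nabla U+\eps^{-2}\chi\,\p_Yb_{-1}\otimes n+O(1+\eps^{-1}\wt).
\]
\item[(iv)] If $A$ vanishes near $t=0$, then $\ua=v$ near $t=0$.
\end{itemize}
\end{prop}

\begin{proof}
Property (iii) follows from the form of $\ua$. We take the $u_j$ divergence free. By \eqref{traces}, the no-slip condition holds provided that, on $\Gamma$,
\begin{equation}\label{bc}
u_j^{\rm tan}+b_j{}_{|Y=0}=0,\qquad u_j\cdot n=-\fn[b_{j-1}]\qquad(j=0,1,2),\qquad \fn[b_2]=0 .
\end{equation}
For two vector fields $a$ and $f$, let $\cL_af=a\cdot\nabla f+\sum_if_i\nabla a_i$ be the Lie derivative of $f$, viewed as a one-form. The operator $\cL_a$ maps gradients to gradients, and
\begin{equation}\label{lie}
\cL_aa\equiv a\cdot\nabla a,\qquad \cL_af\equiv(\curl f)\times a,\qquad [\cL_a,\cL_{\tilde a}]=\cL_{a\cdot\nabla\tilde a-\tilde a\cdot\nabla a}.
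\end{equation}
Finally, let $\xi=\p_\tau^{-1}U$.

\medskip\noindent
\underline{Step 1: sizes of the interactions in the layer.}
We expand
\[
\cN(\ua)-\cN(u^I)=(\p_t-\Delta)u^B+\ua\cdot\nabla u^B+u^B\cdot\nabla u^I
\]
in powers of $\eps$, applying Taylor's formula in $y=\eps Y$ to the outer fields and to the geometric coefficients. Each term contains a profile, so the Taylor remainders decay exponentially. Terms containing a derivative of $\chi$ are $O(\wt)$.

Since $U\cdot n=0$ on $\Gamma$, the normal component of $\ua$ is $O(1+Y)$. Its tangential component is $O(\eps^{-1})$. Also, the normal component of $\cB b$ is $O(\eps\wt)$. The unknowns therefore contribute as follows.
\begin{center}
\begin{tabular}{|c|c|c|}\hline
term & leading contribution (tangential) & all other contributions\\ \hline
$\eps^j\cB b_j$, $j\ge-1$ & $\eps^{j-2}(\p_\tau-\p_Y^2)b_j$ & $O(\eps^{j-1}\wt)$\\ \hline
$\eps^ju_j$, $j\ge0$ & $\eps^{j-2}(u_j\cdot n)_{|\Gamma}\,\p_Yb_{-1}$ & $O(\eps^{j-1}\wt)$\\ \hline
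\end{tabular}
\end{center}
The order $\eps^{-3}$ vanishes by \eqref{stokes}. The normal components at orders $\eps^{-2}$ and $\eps^{-1}$ are scalar profiles $S_0$ and $S_1$, and $S_0$ depends only on $U$ and $b_{-1}$. We remove them by subtracting the gradient of
\[
-\chi\int_Y^\infty(\eps^{-1}S_0+S_1)\,dY'.
\]
Up to $O(\wt)$, the only other effect is the tangential term $\eps^{-1}\chi\nabla_\Gamma\int_Y^\infty S_0$. Using the normal conditions in \eqref{bc}, we arrive at
\begin{equation}\label{layer}
\cN(\ua)-\cN(u^I)\equiv\chi\sum_{j=0}^1\eps^{j-2}\big[(\p_\tau-\p_Y^2)b_j+F_j\big]+O(\wt).
\end{equation}
The profile $F_0$ is determined by $U$ and $b_{-1}$. The profile $F_1$ is determined by $U$, $b_{-1}$, $u_0$ and $b_0$.

\medskip\noindent
\underline{Step 2: the second harmonic and the slip velocity.}
Let $W=U_{|\Gamma}+b_{-1}$. On $\Gamma$ we have $\p_y(U\cdot n)=-\dv_\Gamma U$. Hence the normal velocity in the layer is, at leading order,
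\[
W_n=-Y\dv_\Gamma U-\fn[b_{-1}]+\dv_\Gamma\int_Y^\infty b_{-1}=-\dv_\Gamma\int_0^YW .
\]
It follows that
\[
F_0=\nabla^\Gamma_WW-\nabla^\Gamma_UU+W_n\p_YW+F_0^{\rm lin}.
\]
The curvature terms $F_0^{\rm lin}$ are linear in $b_{-1}$, with coefficients independent of $\tau$, so they have mean zero. The quadratic terms have frequencies $\pm2$ and $0$. Writing $\epsilon_1=e^{-\lambda Y}$, we find
\begin{equation}\label{F0}
\langle F_0\rangle=\frac12\re\Big[\big(|1-\epsilon_1|^2-1\big)\nabla^\Gamma_{\bU^*}\bU-\Big(Y-\frac{1-\epsilon_1^*}{\lambda^*}\Big)\lambda\epsilon_1\,(\dv_\Gamma\bU^*)\,\bU\Big].
\end{equation}
Since $\lambda^2=\lambda/\lambda^*=i$ and $\lambda+\lambda^*=\sqrt2$,
\begin{gather*}
\int_0^\infty Y\big(|1-\epsilon_1|^2-1\big)dY=\frac12,\\
\int_0^\infty Y\Big(Y-\frac{1-\epsilon_1^*}{\lambda^*}\Big)\lambda\epsilon_1\,dY=-2i-i\Big(-i-\frac12\Big)=-1-\frac{3i}2 .
\end{gather*}
Comparison with \eqref{slip} gives $\int_0^\infty Y\langle F_0\rangle\,dY=-v_R$.

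Set $u_0=v+\cQ b_{-1}$, and let $b_0$ be given by Lemma \ref{lem:profile} with $F=F_0$ and $h=-u_0^{\rm tan}$. Then
\begin{equation}\label{b0}
\langle b_0\rangle=\int_Y^\infty(Y'-Y)\langle F_0\rangle\,dY',\qquad \langle b_0\rangle_{|Y=0}=-v_R .
\end{equation}
Because $\langle u_0\rangle=v$ equals $v_R$ on $\Gamma$, condition \eqref{bc} holds for $j=0$.

\medskip\noindent
\underline{Step 3: lifting the traces at the next order.}
The profile $F_1$ is now known. Put $\tilde u_1=-\bP\cL_\xi v+\cQ b_0$, and let $b_1$ be given by Lemma \ref{lem:profile} with $F=F_1$ and $h=-\tilde u_1^{\rm tan}$. The remaining trace $a=-\tilde u_1^{\rm tan}-b_1{}_{|Y=0}$ does not depend on $\tau$. We set $u_1=\tilde u_1+\cT a$. Then \eqref{bc} holds for $j=1$, and the right-hand side of \eqref{layer} is $O(\wt)$.

\medskip\noindent
\underline{Step 4: consistency in the outer domain.}
The field $\eps^{-1}U+\cQ b_{-1}$ is a harmonic gradient. By \eqref{lie},
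\[
\cN(u^I)\equiv\eps^{-1}(\p_\tau u_1+\cL_Uv)+(\p_\tau u_2+g)+r^I,\qquad g=\p_tv-\Delta v+\cL_{u_0}v+\cL_Uu_1,
\]
where $r^I$ is a finite sum of outer fields multiplied by positive powers of $\eps$. We have $u_1\equiv-\cL_\xi v+\cT a$, so the term of order $\eps^{-1}$ is a gradient.

Next, $\langle\cL_U\cT a\rangle=0$, and $\cL_U\cL_\xi+\cL_\xi\cL_U=\p_\tau(\cL_\xi^2)$ has mean zero. Hence
\[
\langle\cL_Uu_1\rangle\equiv-\langle\cL_U\cL_\xi\rangle v=\tfrac12\langle[\cL_\xi,\cL_U]\rangle v=\cL_{v_S}v,
\]
because $\frac12\langle\xi\cdot\nabla U-U\cdot\nabla\xi\rangle=v_S$. Therefore $\langle g\rangle\equiv\p_tv-\Delta v+\cL_{v+v_S}v$, which is a gradient by \eqref{limit}. We set
\[
u_2=-\bP\p_\tau^{-1}(g-\langle g\rangle)+\cQ b_1,\qquad b_2=-(1-Y)e^{-Y}u_2^{\rm tan}{}_{|\Gamma}.
\]
Then $\p_\tau u_2+g\equiv0$. Since $\int_0^\infty(1-Y)e^{-Y}dY=0$, all of \eqref{bc} holds. This proves (i) and (ii).

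The construction is local in $t$. On an interval where $A=0$ we have $U=0$ and $v_{|\Gamma}=0$, and the correctors vanish one after the other. This proves (iv).
\end{proof}

\section{Accuracy of the approximation}\label{sec:acc}

\subsection{The error estimate}

Let $u$ be a Leray solution. The error $w=u-\ua$ belongs to $C_w([0,T];H)\cap L^2(0,T;V)$ and is a weak solution of
\begin{equation}\label{weq}
\p_tw+\ua\cdot\nabla w+w\cdot\nabla\ua+w\cdot\nabla w-\Delta w+r\equiv0 .
\end{equation}
For every $t$ it satisfies
\begin{equation}\label{energy}
\|w(t)\|^2+2\int_0^t\|\nabla w\|^2\le\cE(t):=\|w(0)\|^2-2\int_0^t\!\!\int_\Omega(w\cdot\nabla\ua+r)\cdot w .
\end{equation}
The function $\cE$ is continuous. Proposition \ref{prop:app} and Hardy's inequality give
\begin{equation}\label{split}
\int_\Omega(w\cdot\nabla\ua+r)\cdot w=I_1+I_2+O\big(\|w\|^2+\eps\|\nabla w\|^2+\eps^2\big),
\end{equation}
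where
\[
I_1=\eps^{-1}\int_\Omega(w\cdot\nabla U)\cdot w,\qquad I_2=\eps^{-2}\int_\Omega\chi\,(w\cdot n)\,\p_Yb_{-1}\cdot w .
\]
We start with the outer strain.

\begin{lem}\label{lem:I1}
Let $\eta>0$. If $\|w\|\le1$ on $[0,t]$, then
\[
\Big|\int_0^tI_1\Big|\le C\eps\big(\|w(t)\|^2+\|w(0)\|^2\big)+\int_0^t\big(\eta\|\nabla w\|^2+C_\eta\|w\|^2+C\eps^2\big).
\]
\end{lem}

\begin{proof}
Let $\mathbb A$ be the Stokes operator, with form domain $V$, and let $J=(1+\eps^2\mathbb A)^{-1}$. By the spectral theorem, for $g\in H$,
\[
\|Jg\|\le\|g\|,\qquad \|\nabla Jg\|\le\eps^{-1}\|g\|,\qquad \|w-Jw\|\le\eps\|\nabla w\| .
\]
In particular, $I_1=\eps^{-1}((\nabla U)Jw,Jw)+O(\|w\|\|\nabla w\|)$.

The matrix $\Xi=\nabla\xi$ is bounded and symmetric, and $\frac d{dt}\Xi=\eps^{-2}\nabla U+O(1)$. Since $\p_tw\in L^{4/3}(0,T;V')$, the function $Jw$ is absolutely continuous with values in $H$. With $\phi=J\bP(\Xi Jw)$, we obtain
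\[
I_1=\frac d{dt}\,\eps(\Xi Jw,Jw)-2\eps(\p_tw,\phi)_{V',V}+O\big(\|w\|\|\nabla w\|+\eps\|w\|^2\big).
\]
Here $\|\phi\|+\eps\|\nabla\phi\|\le C\|w\|$. By Proposition \ref{prop:app}(iii) and Hardy's inequality,
\[
\|\ua\cdot\nabla w\|+\|w\cdot\nabla\ua\|\le C\eps^{-1}(\|w\|+\|\nabla w\|).
\]
Equation \eqref{weq} therefore gives
\[
\eps|(\p_tw,\phi)_{V',V}|\le C\|w\|\big(\|\nabla w\|+\|w\|+\|w\|_{L^4}^2+\eps\|r\|\big).
\]
Finally, $\|r\|\le C$ and $\|w\|_{L^4}^2\le C\|w\|^{2-d/2}\|\nabla w\|^{d/2}$. Young's inequality and $\|w\|\le1$ yield $C\|w\|\|w\|_{L^4}^2\le\frac\eta4\|\nabla w\|^2+C_\eta\|w\|^2$. We integrate in time.
\end{proof}

To treat $I_2$ we pass to the units of the layer. Put $x^\sharp=x/\eps$, use $\tau$ as time, and set
\[
w^\sharp=\eps w,\qquad u^\sharp=\eps\ua,\qquad r^\sharp=\eps^3r .
\]
Equation \eqref{weq} keeps its form. We extend $w^\sharp$ and $r^\sharp$ by zero for $\tau<0$.

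Fix $0\le\tau_0\le\tau_1\le T/\eps^2$ and $\sigma_0\in\Gamma$. Choose axes with origin $\sigma_0$ and $e_d=n(\sigma_0)$, and let $\gamma$ parametrize $\Gamma$ as a graph over the tangent plane. The chart
\[
\Theta(X,Y)=\eps^{-1}\gamma(\eps X)+Yn(\gamma(\eps X))
\]
equals the identity up to $O_L(\eps)$ in $C^3$ on $\{|X|<2L,\ 0<Y<2L\}$, uniformly in $\sigma_0$. Let $B$ be the image of this set. The Piola transform
\begin{equation}\label{piola}
z=\det(D\Theta)\,(D\Theta)^{-1}\,w^\sharp\circ\Theta
\end{equation}
is divergence free and vanishes at $Y=0$. Its last component is $z_d=\det(D\Theta)(w^\sharp\cdot n)\circ\Theta$. We define $W$ and $\cA$ by \eqref{Wflat} with $\ba=\bU(\eps^2\tau_0,\sigma_0)$.

\begin{lem}\label{lem:flat}
Let $m=\sup_{[0,\tau_1]}\|w^\sharp\|_{L^2}$. For $\eps\le\eps_0(L)$ and every admissible $\phi$,
\begin{multline*}
\Big|\int_Qz\cdot\cA\phi-\int z(0)\cdot\phi(0)\Big|\\
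\le C_L\Big[(\eps+m)\|\nabla w^\sharp\|_{L^2(I\times B)}+\|r^\sharp\|_{L^2(I\times B)}+\eps\mathbf 1_{0\in I}\|w^\sharp(0)\|_{L^2(B)}\Big]\|\phi\|_\cZ .
\end{multline*}
\end{lem}

\begin{proof}
Let $\psi$ be the field on $B$ whose Piola transform is $\phi$. It is divergence free and vanishes on the wall, so we may use it as a test function in \eqref{weq}:
\[
\int_0^{\tau_1}\!\!\int_B\Big[-w^\sharp\cdot\p_\tau\psi+\nabla w^\sharp:\nabla\psi+\big(u^\sharp\cdot\nabla w^\sharp+w^\sharp\cdot\nabla u^\sharp+w^\sharp\cdot\nabla w^\sharp+r^\sharp\big)\cdot\psi\Big]=\int_Bw^\sharp(0)\cdot\psi(0).
\]
Since $H^2\subset L^\infty$ for $d\le3$, the nonlinear term is bounded by
\[
m\|\nabla w^\sharp\|_{L^2(I\times B)}\|\psi\|_{L^2L^\infty}\le C_L\,m\|\nabla w^\sharp\|_{L^2(I\times B)}\|\phi\|_\cZ .
\]
The form of $\ua$ shows that $u^\sharp\circ\Theta=(W,0)+O_L(\eps)$ on $Q\cap\{\tau>0\}$, together with first space derivatives. After the change of variables, the terms that are linear in $w^\sharp$ therefore equal
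\[
\int_Q\big[-z\cdot\p_\tau\phi+\nabla z:\nabla\phi+(W\cdot\nabla_Xz)\cdot\phi+z_dW'\cdot\phi_h\big]=\int_Qz\cdot\cA\phi,
\]
up to $C_L\eps\|w^\sharp\|_{L^2(I;H^1(B))}\|\phi\|_\cZ$. Poincar\'e's inequality on $B$ bounds this norm of $w^\sharp$ by that of its gradient. The initial term is treated in the same way, using $\|\phi(0)\|_{L^2}\le C\|\phi\|_\cZ$.
\end{proof}

\begin{lem}\label{lem:I2}
Assume \eqref{hyp}. For every $\eta>0$ there are $c_1\in(0,1]$ and $C,\eps_0>0$ such that, if $\eps<\eps_0$ and $\|w\|\le c_1\eps^{(d-2)/2}$ on $[0,t]$, then
\[
\int_0^t|I_2|\le\eta\int_0^t\|\nabla w\|^2+C\big(\|w(0)\|^2+\eps^2\big).
\]
\end{lem}

\begin{proof}
We have $|\p_Yb_{-1}|\le Ce^{-Y/\sqrt2}$. Hardy's inequality gives, with $C_0$ independent of $M$,
\begin{equation}\label{I2}
|I_2|\le C_0\Big(\sup_{Y\ge M}Y^2e^{-Y/\sqrt2}\Big)\|\nabla w\|^2+C_0\|\nabla w\|\;\eps^{-1}\|w\cdot n\|_{L^2(y<M\eps)}.
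\end{equation}
Fix $M$ so that the first term is at most $\frac\eta2\|\nabla w\|^2$.

Let $\eta_1>0$, and let $L$ be given by Lemma \ref{lem:local} for $(\eta_1,M)$. Take $\tau_1=t/\eps^2$. Since $\|w^\sharp\|_{L^2}=\eps^{(2-d)/2}\|w\|$, we have $m\le c_1$. Choose $c_1$ and $\eps_0$ small in terms of $\eta_1$, $M$ and $L$. Lemmas \ref{lem:local} and \ref{lem:flat} then give
\[
\|z_d\|_{L^2(Q')}\le3\eta_1\|\nabla w^\sharp\|_{L^2(I\times B)}+C\big(\|r^\sharp\|_{L^2(I\times B)}+\mathbf 1_{0\in I}\|w^\sharp(0)\|_{L^2(B)}\big).
\]

Let $\tau_0$ run over the multiples of $L$ in $[0,\tau_1]$, and $\sigma_0$ over a maximal $(\eps L/2)$-separated subset of $\Gamma$. For small $\eps$, the images of the sets $Q'$ cover $\{0<\tau<\tau_1,\ Y<M\}$. The sets $I\times B$ overlap a number of times that depends only on $d$. Summing the squares and returning to the original units, we get
\[
\eps^{-2}\int_0^t\|w\cdot n\|^2_{L^2(y<M\eps)}\le C_d\eta_1^2\int_0^t\|\nabla w\|^2+C\Big(\eps^2\int_0^t\|r\|^2+\|w(0)\|^2\Big).
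\]
Since $\|r\|\le C$, the lemma follows from \eqref{I2} when $\eta_1$ is small enough.
\end{proof}

\subsection{The stability inequality}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemmas \ref{lem:I1} and \ref{lem:I2} with $\eta=1/8$, and take $c_0<c_1$. Let $[0,t_*]\subset[0,T]$ be the largest interval on which the continuous function $\cE$ is at most $c_1^2\eps^{d-2}$. By \eqref{energy}, both lemmas apply on this interval. Together with \eqref{split}, they give
\[
\cE(t)\le\Big(\frac12+C\eps\Big)\int_0^t\|\nabla w\|^2+C\eps\|w(t)\|^2+C\big(\|w(0)\|^2+\eps^2\big)+C\int_0^t\|w\|^2 .
\]
For small $\eps$, \eqref{energy} bounds the first two terms on the right by $\frac12\cE(t)$, and the last by $C\int_0^t\cE$. Gronwall's lemma yields
\[
\cE(t)\le C_T\big(\|w(0)\|^2+\eps^2\big)\le C_T\big(c_0^2\eps^{d-2}+\eps^2\big),\qquad t\le t_* .
\]
Since $d\le3$, the right-hand side is less than $c_1^2\eps^{d-2}$ when $c_0$ and $\eps_0$ are small. Hence $t_*=T$, and \eqref{stab} follows from \eqref{energy}.
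\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rest}]
By Proposition \ref{prop:app}(iv) we have $w(0)=0$, so $\|w\|\le C\eps$ on $[0,T]$. Write $\ua-u_\infty=G^\eps(t,t/\eps^2)$, where $G^\eps$ is periodic in its second argument and $\|\p_tG^\eps\|\le C\eps^{-1}$. Its average over one period is thus $\langle G^\eps\rangle(t)+O_{L^2}(\eps)$.

Since $U$, $b_{-1}$ and $\cQ b_{-1}$ have mean zero, $\langle G^\eps\rangle=v+\chi\langle b_0\rangle+O_{L^2}(\eps)$. Finally $\|\chi\langle b_0\rangle\|\le C\eps^{1/2}$. By \eqref{b0}, the reverse inequality holds at every time at which $v_R$ is not identically zero on $\Gamma$.
\end{proof}

\subsection{Failure of the estimate for unstable layers}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Suppose that the conclusion of Theorem \ref{thm:main} holds. We use the chart $\Theta$ at $\sigma_0$, with $\tau_0=0$ and $\tau_1=T/\eps^2$. Let $f_0\in C_c^\infty(\R^d_+)$ be real and non-zero, and let $\delta=\eps^{1/4}$. Choose $w(0)$ so that $w^\sharp(0)$ is supported in the chart and has Piola transform $\delta\Phi[f_0]$.

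Then $\|w(0)\|$ is of order $\delta\eps^{(d-2)/2}$. This is $o(\eps^{(d-2)/2})$ and much larger than $\eps$. So \eqref{stab} applies, and in the units of the layer it reads
\[
\|w^\sharp\|_{L^\infty L^2}+\|\nabla w^\sharp\|_{L^2L^2}\le C\delta\big(\|\Phi[f_0]\|_{L^2}+o(1)\big),
\]
with $C$ independent of $f_0$. Along a subsequence, $z/\delta$ converges weakly on bounded sets to a divergence-free field $Z$ on $\R_+\times\R^d_+$. The limit vanishes at $Y=0$ and satisfies
\[
\nabla Z\in L^2L^2,\qquad \|Z\|_{L^\infty L^2}\le C\|\Phi[f_0]\|_{L^2}.
\]
Lemma \ref{lem:flat} does not use \eqref{hyp}. Since $m=O(\delta)$ and $|r^\sharp|\le C\eps^3$, it gives $\int Z\cdot\cA\phi=\int\Phi[f_0]\cdot\phi(0)$ for all smooth, compactly supported, divergence-free $\phi$.

Take $\phi=\Phi[f]$, use \eqref{AH}, and apply the Fourier transform in $X$. For almost every $k\in\R^{d-1}$, the function $\widehat Z_d$ solves the Orr--Sommerfeld equation for the profile $k\cdot W$, with initial value $|k|^2\widehat f_0$. The relation $\p_Y\widehat Z_d=-ik\cdot\widehat Z_h$ shows that $\widehat Z_d\in L^2_{\rm loc}H_0^2$. Hence $\widehat Z_d$ is the solution given by Lemma \ref{lem:OS}. Call its propagator $E_k(\tau)$.

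The same relation gives $\|\widehat Z_d\|_{|k|}\le|k|\|\widehat Z\|_{L^2}$. Also, the Fourier transform of $\Phi[f_0]$ has $L^2_Y$ norm $|k|\|\widehat f_0\|_{|k|}$. Therefore, for all $\tau\ge0$,
\[
\int|k|^2\|E_k(\tau)\widehat f_0\|_{|k|}^2\,dk\le C\int|k|^2\|\widehat f_0\|_{|k|}^2\,dk .
\]
By linearity and density, this extends to every $\widehat f_0\in L^2(\R^{d-1};H_0^1)$ with compact support away from $k=0$. Norm continuity in $k$ then implies $\sup_\tau\|E_k(\tau)\|<\infty$ for every $k\ne0$.

But $E_k(2\pi j)=E_k(2\pi)^j$, and a shift in $\tau$ does not change the spectral radius of the propagator over one period. So $\cM(|k\cdot\ba|/|k|,|k|)$ has spectral radius at most $1$ for all $k\neq0$, where $\ba=\bU(0,\sigma_0)$. This contradicts the hypothesis.
\end{proof}

\section*{Appendix}

We recall the classical facts about weak and strong solutions used above; see \cite{So}.

\medskip\noindent
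{\bf Leray solutions.} Let $u_*$ be a divergence-free field that vanishes on $\Gamma$, with $u_*-u_\infty\in C^1([0,T];H^\infty)$. Since $\p_tu_\infty$ is a gradient, $\cN(u_*)\equiv r_*$ for some $r_*\in C([0,T];L^2)$. A Leray solution of \eqref{NS} is a field $u=u_*+w$ such that $w\in C_w([0,T];H)\cap L^2(0,T;V)$ satisfies \eqref{weq} weakly and \eqref{energy} for all $t$, with $(u_*,r_*)$ in place of $(\ua,r)$.

The terms containing $u_*$ are linear in $w$ and have bounded coefficients. The Galerkin method therefore gives such a solution for every $w(0)\in H$. The definition does not depend on $u_*$. Indeed, the difference of two choices is a smooth test function with values in $V$, and inserting it in the weak formulation turns one energy inequality into the other, as in the proof of weak--strong uniqueness. In particular, we may take $u_*=\ua$.

\medskip\noindent
{\bf The streaming system.} The field $v-\cT v_R$ solves the Navier--Stokes equations with homogeneous boundary conditions, a smooth force, and linear terms of order at most one with smooth bounded coefficients. If $A$ vanishes near $t=0$ and $v(0)=0$, all compatibility conditions hold. The theory of strong solutions then gives a unique solution that is smooth in time with values in $H^\infty$. It is global for $d=2$, and defined on a maximal interval for $d=3$.

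\begin{thebibliography}{99}

\bibitem{BDS} R. Bianchini, A.-L. Dalibard, L. Saint-Raymond, Near-critical reflection of internal waves, \emph{Anal. PDE} 14 (2021); arXiv:1902.06669.

\bibitem{BB} P. J. Blennerhassett, A. P. Bassom, The linear stability of flat Stokes layers, \emph{J. Fluid Mech.} 464 (2002).

\bibitem{CPV} V. V. Chepyzhov, V. Pata, M. I. Vishik, Averaging of 2D Navier--Stokes equations with singularly oscillating forces, \emph{Nonlinearity} 22 (2009).

\bibitem{CL} A. D. D. Craik, S. Leibovich, A rational model for Langmuir circulations, \emph{J. Fluid Mech.} 73 (1976).

\bibitem{DG} B. Desjardins, E. Grenier, Linear instability implies nonlinear instability for various types of viscous boundary layers, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003).

\bibitem{HJ} J. N. Hunt, B. Johns, Currents induced by tides and gravity waves, \emph{Tellus} 15 (1963).

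\bibitem{IM} K. Ilin, A. Morgulis, On the steady streaming induced by vibrating walls, \emph{SIAM J. Appl. Math.} 72 (2012).

\bibitem{KD} C. von Kerczek, S. H. Davis, The stability of oscillatory Stokes layers, \emph{Stud. Appl. Math.} 51 (1972).

\bibitem{Le} V. B. Levenshtam, Asymptotic expansion of the solution to the problem of vibrational convection, \emph{Comput. Math. Math. Phys.} 40 (2000).

\bibitem{LH} M. S. Longuet-Higgins, Mass transport in water waves, \emph{Philos. Trans. Roy. Soc. London A} 245 (1953).

\bibitem{MR} N. Masmoudi, F. Rousset, Stability of oscillating boundary layers in rotating fluids, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008).

\bibitem{Ny} W. L. Nyborg, Acoustic streaming near a boundary, \emph{J. Acoust. Soc. Amer.} 30 (1958).

\bibitem{Ra} Lord Rayleigh, On the circulation of air observed in Kundt's tubes, and on some allied acoustical problems, \emph{Philos. Trans. Roy. Soc. London} 175 (1884).

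\bibitem{Ri1} N. Riley, Oscillatory viscous flows. Review and extension, \emph{J. Inst. Math. Appl.} 3 (1967).

\bibitem{Ri2} N. Riley, Steady streaming, \emph{Annu. Rev. Fluid Mech.} 33 (2001).

\bibitem{Ro} F. Rousset, Stability of large Ekman boundary layers in rotating fluids, \emph{Arch. Ration. Mech. Anal.} 172 (2004).

\bibitem{Sc} H. Schlichting, Berechnung ebener periodischer Grenzschichtstr\"omungen, \emph{Phys. Z.} 33 (1932).

\bibitem{Sch} S. Schochet, Fast singular limits of hyperbolic PDEs, \emph{J. Differential Equations} 114 (1994).

\bibitem{Si} I. B. Simonenko, A justification of the averaging method for a problem of convection in a field of rapidly oscillating forces and for other parabolic equations, \emph{Math. USSR-Sb.} 16 (1972).

\bibitem{So} H. Sohr, \emph{The Navier--Stokes Equations: An Elementary Functional Analytic Approach}, Birkh\"auser, 2001.

\bibitem{St} J. T. Stuart, Double boundary layers in oscillatory viscous flow, \emph{J. Fluid Mech.} 24 (1966).

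\end{thebibliography}

\end{document}
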